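\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\WB}{{\mathcal W}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\one}{{\mathbf 1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[The ideals of the walled Brauer algebras]{On the ideals of the
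walled Brauer algebras and the multilinear Specht problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G05; Secondary 16R10, 20C32, 13E05}

\begin{abstract}
We show that the tensor ideals of the walled Brauer category fail the
ascending chain condition in every positive characteristic, for every
parameter in the prime field. So do the ideals in the group algebra of
the finitary symmetric group, and the equivariant ideals in the
coordinate ring of infinite matrices. We also obtain an infinite
independent system of multilinear identities for associative algebras.
Thus in positive characteristic Specht's problem has a negative answer
even for multilinear identities.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be the natural module for $\GL_n$ over a field $k$. The
equivariant endomorphisms of $W^{\otimes r}$ are spanned by the
permutations in $\Sigma_r$, and those of
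$W^{\otimes r}\otimes(W^*)^{\otimes s}$ by the diagrams which form a
basis of the walled Brauer algebra $B_{r,s}(n)$. Both statements hold
in every characteristic \cite{dp}. The algebra $B_{r,s}(\delta)$, which
goes back to Turaev \cite{tur} and Koike \cite{koike}, makes sense for
each $\delta\in k$. Cox, De Visscher, Doty and Martin \cite{cddm}
studied these algebras for all $r$ and $s$ at once, as a tower. They
found the blocks in characteristic zero, and in characteristic $p$ they
proved a linkage principle for $\delta$ in the prime field.

The whole tower can be assembled into one monoidal category
$\WB(\delta)$, and it is natural to ask for its tensor ideals. These are
the systems of relations which can hold between diagrams when $W$ is
replaced by an object of dimension $\delta$ in an arbitrary symmetric
monoidal category. In the language of Razmyslov \cite{raz} they are the
systems of multilinear trace identities. In characteristic zero the
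nonzero tensor ideals form a descending chain \cite{cou18}, and so each
is finitely generated.

This is one of a group of related finiteness theorems in characteristic
zero. Formanek and Lawrence \cite{fl} proved the ascending chain
condition for two-sided ideals in the group algebra of
$\Sigma_\infty=\bigcup_d\Sigma_d$. The coordinate rings of infinite
general, symmetric and skew-symmetric matrices satisfy the same
condition for $\GL$-stable ideals, and Nagpal, Sam and Snowden
\cite{nss} extended this to equivariant modules. Deepest of all is
Kemer's solution \cite{kemer} of Specht's problem: every system of
identities for associative algebras is equivalent to a finite one.

Much less is known in characteristic $p$. The maximal ideals of
$k\Sigma_\infty$ were found for odd $p$ by Baranov and Kleshchev
\cite{bk}; see \cite{cou26} for $p=2$, and \cite{cou24} for the
connection with tensor categories. Ganapathy \cite{gan} has constructed
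an infinite ascending chain of $\GL$-stable ideals for skew-symmetric
matrices in characteristic two. Belov \cite{belov}, Grishin
\cite{grishin} and Shchigolev \cite{shch} gave systems of identities
with no finite basis, but their identities are not multilinear. In
characteristic zero every identity is equivalent to multilinear ones,
and Kemer's theorem says precisely that the ideals of the associative
operad satisfy the ascending chain condition. The examples just cited
leave this statement undecided in characteristic $p$. (For Lie algebras
a multilinear counterexample goes back to Vaughan-Lee \cite{vl}.) We
know of no earlier answer for $k\Sigma_\infty$, for multilinear
associative identities, or for $\GL$-stable ideals in odd
characteristic.

We will show that these finiteness theorems fail in every positive
characteristic. Our main result, Theorem \ref{main}, gives for each
$\delta\in\FF_p$ an infinite family of morphisms in $\WB(\delta)$, none
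of which lies in the tensor ideal generated by the others. The same
family works for $k\Sigma_\infty$ and for general matrices (Corollaries
\ref{symgroup} and \ref{matrices}). In Theorem \ref{specht} we obtain
infinitely many multilinear identities, none of which is a consequence
of the others.

Section \ref{basics} recalls the category $\WB(\delta)$ and disposes of
the case $\delta\notin\FF_p$. The main new idea is in Section
\ref{frob}. If a sum of terms vanishes, then the sum of their $p$th
powers can formally be divided by $p$. Applied to a quadratic Pl\"ucker
relation this gives a function of degree $2p$ on the Grassmannian, and
we show that the relation can be recovered equivariantly from the
differential of this function. The infinite Grassmannian has infinitely
many independent Pl\"ucker relations. In Section \ref{glsec} we use Howe
duality to turn these into independent invariants in tilting modules for
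$\GL_n$.

In Section \ref{mainsec} we move these invariants into mixed tensor
space with the help of Steinberg modules, which proves the main theorem.
They can then be read as trace identities, and in Section \ref{pisec} we
remove the traces. In Section \ref{brauersec} we replace the
Grassmannian by the spinor variety. This deals with the ordinary Brauer
algebra, and with symmetric and skew-symmetric matrices, in odd
characteristic.

Apart from standard material in \cite{jan}, the construction requires
only the first fundamental theorem of invariant theory \cite{dp} and
Howe duality for exterior algebras \cite{donkin,ar}.

\section{The walled Brauer category}\label{basics}

Let $k$ be a field and $\delta\in k$. The objects of the \emph{walled}
(or \emph{oriented}) \emph{Brauer category} $\WB(\delta)$ are the words
in two letters $V$ and $V^*$. A \emph{diagram} between two words is
obtained by writing them in two rows and joining the letters in pairs,
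so that each edge joins either equal letters in different rows or
distinct letters in the same row. The diagrams form a basis for the
space of morphisms. They are composed by stacking, with a factor
$\delta$ for each closed loop, and tensored by juxtaposition. This gives
a symmetric monoidal category with duals, whose unit $\one$ is the empty
word. We have
$$\End(V^{\otimes r}\otimes(V^*)^{\otimes s})=B_{r,s}(\delta)
\quad\text{and}\quad \End(V^{\otimes d})=k\Sigma_d.$$

If $W$ is a vector space whose dimension equals $\delta$ in $k$, then
there is a symmetric monoidal functor from $\WB(\delta)$ to finite
dimensional $\GL(W)$-modules which takes $V$ to $W$. By \cite{dp} the
resulting map
\begin{equation}\label{fft}
k\Sigma_d\longrightarrow\End_{\GL(W)}(W^{\otimes d})
\end{equation}
is surjective.

In any $k$-linear symmetric monoidal category with duals, a \emph{tensor
ideal} is a collection of subspaces of the morphism spaces which is
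closed under composing and tensoring with arbitrary morphisms. We will
call a morphism $\one\to T$ an \emph{invariant} in $T$. By duality a
morphism $X\to Y$ corresponds to an invariant in $Y\otimes X^*$, and the
two generate the same tensor ideal. Thus a tensor ideal in $\WB(\delta)$
is determined by its intersections with the algebras $k\Sigma_d$, or
equally by a submodule in each of the cell modules
$\Delta_{d,d}(\emptyset,\emptyset)$ of \cite{cddm}.

\begin{defn}
A family of morphisms is \emph{independent} if none of them lies in the
tensor ideal generated by the others. A family of vectors in a module is
\emph{independent} if none of them lies in the submodule generated by
the others.
\end{defn}

Invariants will always be regarded as morphisms for this purpose.
Distinct subsets of an independent family generate distinct ideals.
Hence an infinite independent family gives both a strictly ascending
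chain and a continuum of ideals.

The next lemma is a form of Coulembier's description \cite{cou18} of
tensor ideals in terms of invariants.

\begin{lem}\label{indep}
A family of invariants $f_i:\one\to T_i$ is independent if and only if
no $f_i$ is a finite sum $\sum_{l\neq i}\phi_lf_l$ with
$\phi_l\in\Hom(T_l,T_i)$.
\end{lem}
\begin{proof}
An invariant in the tensor ideal generated by $f_l$ is a sum of
morphisms $a\circ(f_l\otimes\mathrm{id}_Z)\circ b$ with $b:\one\to Z$.
Each of these equals $a\circ(\mathrm{id}_{T_l}\otimes b)\circ f_l$.
\end{proof}

\begin{rem}\label{easy}
(i) If the image of a family under a linear monoidal functor is
independent, then so is the family itself.\\
(ii) If in Lemma \ref{indep} each $T_i$ is a finite direct sum, then we
can replace each $f_i$ by one of its components without losing
independence. It is enough to pick a component outside the ideal
generated by the $f_l$ with $l\neq i$.\\
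(iii) Independence is preserved by extending the ground field, as the
formation of the ideal generated by a set commutes with such extensions.
\end{rem}

When $\delta$ lies outside the prime field there is nothing to classify,
by the usual argument with the trace form.

\begin{prop}\label{generic}
If $k$ has characteristic $p>0$ and $\delta\notin\FF_p$, then
$\WB(\delta)$ has no nonzero proper tensor ideal.
\end{prop}
\begin{proof}
A nonzero tensor ideal contains some nonzero $x\in k\Sigma_d$, and hence
contains the categorical trace of $xy$ for all $y\in k\Sigma_d$. A
permutation $\sigma$ with $c(\sigma)$ cycles has trace
$\delta^{c(\sigma)}$, so the trace of $xy$ is the coefficient of $1$ in
$xyz$, where $z=\sum_\sigma\delta^{c(\sigma)}\sigma$. By \cite{jucys} we
have $z=\prod_a(\delta+J_a)$, where the $J_a$ are the Jucys--Murphy
elements. These have eigenvalues in $\FF_p$, so $z$ is invertible.
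Therefore some $xy$ has nonzero trace, and the ideal contains the
identity of $\one$.
\end{proof}

By Remark \ref{easy}(iii) we may carry out all of our constructions over
the prime field. \emph{From now on the ground field is $\FF_p$ unless
otherwise stated.} Algebraic groups are split group schemes and their
modules are rational; the results which we quote for algebraically
closed fields are unaffected by this choice. We write $\Delta(\lambda)$,
$\nabla(\lambda)$ and $L(\lambda)$ for the Weyl, induced and simple
modules of highest weight $\lambda$ for a connected reductive group $G$.
The $m$th Frobenius kernel is denoted by $G_m$, and the $m$th Frobenius
twist of a module $N$ by $N^{F^m}$. This twist has the same underlying
space and the same submodules as $N$. The submodule generated by a
vector $y$ is $\Dist(G)y$, where $\Dist(G)$ is the algebra of
distributions.

\section{Quadratic relations and the Frobenius morphism}\label{frob}

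In this section $G$ is $\GL_{2M}$ with $M\geq2$, or $\Spin_{2M}$ with
$M\geq4$. (The second case will not be needed until Section
\ref{brauersec}.) Let $\omega$ be the highest weight of the $M$th
exterior power of the natural module, respectively of a half-spin
module. This weight is minuscule, and there is a unique simple root
$\alpha$ with $\langle\omega,\alpha^\vee\rangle\neq0$. The roots $\beta$
with $\langle\omega,\beta^\vee\rangle<0$ form a single orbit under the
stabiliser of $\omega$ in the Weyl group. We denote the root vectors in
the Lie algebra by $X_\beta$.

Let $R_1=L(\omega)$, with highest weight vector $t$, and let
$v\in R_1^*$ be the lowest weight vector with $\langle t,v\rangle=1$.
Identify $\xi\in R_1$ with the function $g\mapsto\langle\xi,gv\rangle$
on $G$, and let $R=\bigoplus_nR_n$ be the subalgebra of $\FF_p[G]$
generated by $R_1$. This is the homogeneous coordinate ring of the
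Grassmannian, respectively of the spinor variety. By construction $R_n$
is dual to the submodule
$$D_n=\Dist(G)\,v^{\otimes n}\subseteq(R_1^*)^{\otimes n}.$$
By \cite[II.14.20]{jan} we have $R_n=\nabla(n\omega)$. In particular
$R_n$ has simple socle $L(n\omega)$, generated by $t^n$.

Our aim is to find the quadratic relations of $R$ inside $R_{2p}$. We
begin with two general observations.

\begin{lem}\label{socle}
Let $Y$ be a $G$-module whose socle over $G_1$ is $L(\lambda)$, with
$\lambda$ restricted, and let $y$ be a highest weight vector of this
socle. Then every nonzero submodule of $Y\otimes R_n^F$ contains
$y\otimes t^n$.
\end{lem}
\begin{proof}
A nonzero submodule meets the $G_1$-socle, which is
$L(\lambda)\otimes R_n^F$. As $L(\lambda)$ is absolutely simple for
$G_1$ \cite[II.3.15]{jan}, the $G$-submodules of this socle are the
$L(\lambda)\otimes N^F$ with $N$ a submodule of $R_n$. If $N\neq0$ then
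$t^n\in N$.
\end{proof}

\begin{lem}\label{head}
Let $N$ be generated by a highest weight vector $y$ of weight $p\omega$,
and let $N'$ be the submodule generated by $X_{-\alpha}y$. Then
$X_{-\alpha}y$ is zero or a highest weight vector, and there is an
isomorphism $N/N'\cong R_1^F$ taking $y$ to $t$.
\end{lem}
\begin{proof}
The only weight of $N$ above $p\omega-\alpha$ is $p\omega$, and
$X_\alpha X_{-\alpha}y=py=0$. This proves the first claim, and shows
that $y\notin N'$.

Consider the image of $y$ in $N/N'$. It is killed by the Lie algebra of
the torus, as its weight is divisible by $p$. It is killed by $X_\beta$
when $\langle\omega,\beta^\vee\rangle\geq0$, as $p\omega+\beta$ is then
not a weight of $N$. Finally it is killed by $X_{-\alpha}$, and hence by
the remaining root vectors, which up to sign are conjugate to
$X_{-\alpha}$ under the stabiliser of the line through $y$. Thus $G_1$
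fixes this vector, and being normal it acts trivially on $N/N'$.
Therefore $N/N'$ is the twist of a nonzero quotient of
$\Delta(\omega)=L(\omega)$.
\end{proof}

Let $\Omega$ be the module of differentials of $\FF_p[G]$. It is free
over $\FF_p[G]$, and $d:\FF_p[G]\to\Omega$ is a $G$-homomorphism whose
kernel consists of the $p$th powers. Let $Y$ be the $G$-submodule of
$\Omega$ generated by $t^{p-1}dt$.

\begin{lem}\label{Ylem}
There is a short exact sequence
$$0\longrightarrow L(p\omega-\alpha)\longrightarrow Y
\stackrel{\pi}{\longrightarrow}R_1^F\longrightarrow0.$$
The weight $p\omega-\alpha$ is restricted, and $L(p\omega-\alpha)$ is
the socle of $Y$ over $G_1$. For every weight vector $a\in R_1$ we have
$a^{p-1}da\in Y$ and $\pi(a^{p-1}da)=a$.
\end{lem}
\begin{proof}
Set $y=t^{p-1}dt$ and $t'=X_{-\alpha}t$. Then
$$X_{-\alpha}y=(p-1)t^{p-2}t'\,dt+t^{p-1}dt'=d(t^{p-1}t').$$
The weight $p\omega-\alpha$ takes the value $p-2$ on $\alpha^\vee$, the
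value $1$ on the adjacent simple coroots, and $0$ on the others. So it
is restricted and not divisible by $p$. In particular $t^{p-1}t'$ is not
a $p$th power, and $X_{-\alpha}y$ generates a nonzero submodule $Y'$.

By Lemma \ref{head}, the radical of $\Delta(p\omega)$ is generated by a
highest weight vector of weight $p\omega-\alpha$. Dually,
$R_p/L(p\omega)$ has simple socle $L(p\omega-\alpha)$. This socle
contains the class of $t^{p-1}t'$, as the weight $p\omega-\alpha$ has
multiplicity one in $R_p$. Now $L(p\omega)$ consists of $p$th powers, so
$d$ factors through $R_p/L(p\omega)$, and hence
$Y'\cong L(p\omega-\alpha)$. Applying Lemma \ref{head} to $Y$ gives the
exact sequence, with $\pi(y)=t$. Every weight vector of $R_1$ is a
scalar multiple of a Weyl group translate of $t$, and $c^p=c$ for
scalars $c$, so the last assertion follows.

The $G_1$-socle of $Y$ is a $G$-submodule containing $Y'$, and so equals
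$Y'$ or $Y$. In the second case we would have $Y=Y'\oplus Y^{G_1}$, as
$Y'$ is a nontrivial simple $G_1$-module. Comparing weights would then
give $y\in Y^{G_1}$, which contradicts $X_{-\alpha}y\neq0$.
\end{proof}

By a \emph{quadratic relation} we will mean an equation
$$a_1b_1+\cdots+a_Nb_N=0$$
in $R$, where the $a_i$ and $b_i$ are weight vectors in $R_1$ and all of
the products $a_ib_i$ have the same weight. We attach to it its
\emph{polarisation} and its \emph{carry}, given respectively by
$$q=\sum_i(a_i\otimes b_i+b_i\otimes a_i)\in R_1\otimes R_1
\quad\text{and}\quad h=\Phi(a_1b_1,\ldots,a_Nb_N)\in R_{2p}.$$
Here $\Phi$ is the integer polynomial
$$\Phi(c_1,\ldots,c_N)=
\frac1p\big(c_1^p+\cdots+c_N^p-(c_1+\cdots+c_N)^p\big)$$
familiar from the addition of Witt vectors. Both $q$ and $h$ lie in a
single weight space. The calculation of $dh$ below is the one which
underlies the Cartier operator.

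\begin{thm}\label{carry}
There is a submodule $P$ of $R_{2p}$ and a $G$-homomorphism
$$\kappa:P\longrightarrow(R_1\otimes R_1)^F$$
such that for every quadratic relation, with carry $h$ and polarisation
$q$, we have $h\in P$ and $\kappa(h)=q$.
\end{thm}
\begin{proof}
Define a $G$-homomorphism $\mu:Y\otimes R_1^F\to\Omega$ by
$\mu(y\otimes b)=b^py$. By Lemmas \ref{socle} and \ref{Ylem}, a nonzero
kernel would contain $d(t^{p-1}t')\otimes t$. But
$t^p\,d(t^{p-1}t')\neq0$, and so $\mu$ is injective. Let $P$ be the set
of $h\in R_{2p}$ with $dh$ in the image of $\mu$, and set
$\kappa=(\pi\otimes\mathrm{id})\circ\mu^{-1}\circ d$.

We have $\partial\Phi/\partial c_i=c_i^{p-1}-(c_1+\cdots+c_N)^{p-1}$.
So the carry of a quadratic relation satisfies
$$dh=\sum_i(a_ib_i)^{p-1}d(a_ib_i)=
\mu\Big(\sum_i\big(a_i^{p-1}da_i\otimes b_i+
b_i^{p-1}db_i\otimes a_i\big)\Big),$$
and the result follows from the formula for $\pi$ in Lemma \ref{Ylem}.
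\end{proof}

\begin{example}
Let $p=2$ and $G=\GL_4$, so that $R$ is defined by one relation
$c_1+c_2+c_3=0$. Its polarisation is an $\mathrm{SL}_4$-invariant, and
its carry is $c_1c_2+c_1c_3+c_2c_3$. The module $R_4$ has dimension
$105$. The squares account for $20$ dimensions and
$L(2\omega-\alpha)\otimes R_1^F$ for $14\cdot6=84$. The carry spans the
remaining one-dimensional quotient.
\end{example}

To reach all values of $\delta$ we will need degrees other than $2p$.
Let $\cN$ be the smallest set of integers which contains $2p$, and which
contains $pn+r$ whenever $n\in\cN$ and $0\leq r<p$. Given a carry $h$ we
define $h^{(n)}\in R_n$ for $n\in\cN$ by
$$h^{(2p)}=h\quad\text{and}\quad h^{(pn+r)}=t^r\big(h^{(n)}\big)^p.$$

\begin{cor}\label{carryindep}
Suppose that a family of quadratic relations has independent
polarisations $q_i$ in $R_1\otimes R_1$, and let $h_i$ be the
corresponding carries. Then the $h_i^{(n)}$ are independent in $R_n$ for
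every $n\in\cN$.
\end{cor}
\begin{proof}
For $n=2p$ apply $\kappa$. Now assume the result for $n$, and let
$0\leq r<p$. By Lemma \ref{socle} the homomorphism
$L(r\omega)\otimes R_n^F\to R_{pn+r}$ given by
$a\otimes b\mapsto ab^p$ is injective. If $N$ is the submodule generated
by the $h_l^{(n)}$ with $l\neq i$, then $L(r\omega)\otimes N^F$ contains
$t^r\otimes h_l^{(n)}$ for all $l\neq i$, but not for $l=i$. This gives
the result for $pn+r$.
\end{proof}

\section{Independent invariants for the general linear group}
\label{glsec}

We now apply these results to Grassmannians of increasing size. Let
$U_M$ have basis $u_a$ for $-M<a\leq M$, with dual basis $e_a$, and let
$G(M)=\GL(U_M)$. We take $U_M^*$, with its basis in increasing order, as
the natural module for this group. For a set of indices $I$ we write
$u_I$ and $e_I$ for the corresponding exterior products in increasing
order. The objects from Section \ref{frob} will be denoted by $R_n(M)$
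and $D_n(M)$. Thus $R_1(M)=\Lambda^MU_M^*$, and $t=e_I$ and $v=u_I$ for
$I=\{1-M,\ldots,0\}$.

There are $G(M)$-homomorphisms from level $M$ to level $M+1$ given by
\begin{equation}\label{levels}
u_I\longmapsto u_{\{-M\}\cup I}\quad\text{and}\quad
e_I\longmapsto e_{\{-M\}\cup I}.
\end{equation}
They preserve $v$, $t$ and the pairing. The first embeds $D_n(M)$ in
$D_n(M+1)$. The second is the transpose of the map which contracts with
$e_{-M}$ and sets $u_{M+1}$ to zero. As that map takes decomposable
vectors to decomposable vectors, we obtain an algebra homomorphism
$R(M)\to R(M+1)$. It is injective because it preserves the pairing.

Let $j$ be even with $2\leq j\leq M$, and set $C=\{1-M,\ldots,-j\}$ and
$S=\{1-j,\ldots,j\}$. For $A\subseteq S$ let $A'=S\setminus A$, and
define a sign by $e_A\wedge e_{A'}=\varepsilon(A)e_S$. If $|A|=j$ then
$\varepsilon(A)=\varepsilon(A')$, and we have the quadratic relation
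\begin{equation}\label{plucker}
\sum_{|A|=j,\ j\in A}\varepsilon(A)\,e_{C\cup A}\,e_{C\cup A'}=0
\end{equation}
in $R(M)$. Indeed for $M=j$, twice this equation is an identity over
$\ZZ$, expressing that $\xi\wedge\xi=0$ for decomposable $\xi$. We may
divide it by two, and the general case then follows by
(\ref{levels}). The polarisation of (\ref{plucker}) is
$$\sum_{|A|=j}\varepsilon(A)\,e_{C\cup A}\otimes e_{C\cup A'}.$$
For $i\geq1$ let $q_i$ and $h_i$ be the polarisation and carry of
(\ref{plucker}) for $j=j_i=2p^{2i}$.

\begin{lem}\label{qindep}
For each $M$ the vectors $q_i$ with $j_i\leq M$ are independent in
$R_1(M)\otimes R_1(M)$.
\end{lem}
\begin{proof}
The line through $q_i$ is stable under the parabolic subgroup which
preserves the spans of $\{e_a:a\in C\}$ and of $\{e_a:a\in C\cup S\}$.
So $q_i$ is a highest weight vector, of weight $(2^{M-j_i},1^{2j_i})$.
These weights strictly decrease with $i$. Hence the weight of $q_i$ does
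not occur in the submodule generated by $q_l$ for $l>i$, and it is
enough to find a homomorphism which kills $q_l$ for all $l<i$ but does
not kill $q_i$.

Writing $\Lambda^a$ for $\Lambda^aU_M^*$, consider the composite of
comultiplication and multiplication
$$\theta_a:\Lambda^M\otimes\Lambda^M\longrightarrow
\Lambda^M\otimes\Lambda^a\otimes\Lambda^{M-a}\longrightarrow
\Lambda^{M+a}\otimes\Lambda^{M-a}.$$
When this is applied to the polarisation of (\ref{plucker}), every term
in which an index from $C$ is moved vanishes. So the result is zero if
$a>j$. If $a\leq j$ then by coassociativity it equals
$$\pm\binom{j+a}{a}\sum_{B\subseteq S,\ |B|=j+a}
\varepsilon(B)\,e_{C\cup B}\otimes e_{C\cup B'}.$$
Take $a=p^{2i}-1$. Then $a>j_l$ for all $l<i$, while
$\binom{j_i+a}{a}\equiv1\pmod p$ by Lucas' theorem.
\end{proof}

Fix $n\in\cN$, and let $R_n(\infty)$ and $D_n(\infty)$ be the unions of
the $R_n(M)$ and of the $D_n(M)$. These are modules for
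$\bigcup_M\Dist(G(M))$, with a nondegenerate invariant pairing between
them. Each is the direct sum of its weight spaces, where a weight
records the number $\gamma_a$ of occurrences of each index $a\in\ZZ$.
(Thus $\gamma_a=n$ for $a\ll0$ and $\gamma_a=0$ for $a\gg0$.) Only
finitely many $n$-tuples of index sets have a given weight. So
corresponding weight spaces are finite dimensional and dual to each
other.

\begin{prop}\label{dualindep}
The module $D_n(\infty)$ contains an infinite independent family of
weight vectors.
\end{prop}
\begin{proof}
The elements $h_i^{(n)}$ are compatible with (\ref{levels}), and so
define weight vectors in $R_n(\infty)$. Any dependence between them
would occur at some finite level. Hence they are independent by Lemma
\ref{qindep} and Corollary \ref{carryindep}.

Let $P_i$ be the submodule generated by the $h_l^{(n)}$ with $l\neq i$.
It is the sum of its weight spaces, so there is a weight vector
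$y_i\in D_n(\infty)$ which annihilates $P_i$ but not $h_i^{(n)}$. If
$l\neq i$ then $y_l$ annihilates the submodule generated by
$h_i^{(n)}$, and so the submodule generated by $y_l$ annihilates
$h_i^{(n)}$. Therefore $y_i$ does not lie in the sum of these
submodules.
\end{proof}

We will need the following form of Howe duality, due to Donkin
\cite[Section 3]{donkin} and to Adamovich and Rybnikov \cite{ar}.

\begin{thm}\label{howe}
For finite dimensional spaces $W$ and $U$, every $\GL(W)$-endomorphism
of $\Lambda(W\otimes U)$ is given by the action of an element of
$\Dist(\GL(U))$.
\end{thm}

Recall that a finite dimensional module is \emph{tilting} if it has both
a Weyl filtration and a good filtration. Exterior powers of $W$ and
$W^*$ are tilting, as are tensor products and summands of tilting
modules \cite[II.E]{jan}.

\begin{thm}\label{glinv}
Let $W$ have dimension $n\in\cN$. Then there is an infinite independent
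family of invariants in tilting modules for $\GL(W)$.
\end{thm}
\begin{proof}
A basis of $W$ identifies $\Lambda(W\otimes U_M)$ with
$\Lambda(U_M)^{\otimes n}$ as a $G(M)$-module. The group $\GL(W)$ acts
on $v^{\otimes n}$ by $\det^M$. As the two actions commute, it acts on
the whole of $D_n(M)$ by this character.

Let $y_i$ be as in Proposition \ref{dualindep}, of weight $\gamma$ say,
and choose $M$ with $y_i\in D_n(M)$. The corresponding weight space of
$\Lambda(W\otimes U_M)$ is $\bigotimes_a\Lambda^{\gamma_a}W$. So $y_i$
defines an invariant $f_i$ in the tilting module
$$T_i={\det}^{-M}\otimes\bigotimes_{-M<a\leq M}\Lambda^{\gamma_a}W.$$
Passing from $M$ to $M+1$ multiplies $y_i$, up to sign, by a generator
of $\Lambda^n(W\otimes u_{-M})$. Thus the pair $(T_i,f_i)$ does not
depend on $M$ up to isomorphism.

Suppose that $f_i$ is a finite sum $\sum_{l\neq i}\phi_lf_l$, and choose
$M$ large enough for all of the terms involved. Extend each $\phi_l$ by
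zero on the other weight spaces to a $\GL(W)$-endomorphism of
$\Lambda(W\otimes U_M)$. By Theorem \ref{howe} we obtain
$y_i\in\sum_{l\neq i}\Dist(G(M))y_l$, which is a contradiction. The
result follows from Lemma \ref{indep}.
\end{proof}

\section{The ideals of the walled Brauer category in positive
characteristic}\label{mainsec}

The modules $T_i$ above need not be summands of mixed tensor space, so
Theorem \ref{glinv} does not yet say anything about diagrams. We will
repair this by tensoring a Frobenius twist with a Steinberg module. The
same operation was used by Andersen \cite{andersen} to study cells of
tilting modules.

Let $W$ have dimension $n$. With Section \ref{brauersec} in mind, we let
$H$ be either $\GL(W)$, or $\SO(W)$ with $n$ and $p$ odd. By a
\emph{tensor space} we mean a module
$W^{\otimes r}\otimes(W^*)^{\otimes s}$, where $r+s$ is required to be
even if $H=\SO(W)$. In both cases the exterior powers of $W$ and $W^*$
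are tilting. By considering highest weights we see that every
indecomposable tilting module is a summand of a tensor product of such
powers. For $\SO(W)$ these can be taken of even degree, as
$\Lambda^aW\cong\Lambda^{n-a}W$.

Let $\St_m$ be the $m$th Steinberg module, of highest weight
$(p^m-1)\rho$, where for $\GL(W)$ we take $\rho=(n-1,\ldots,1,0)$. It is
tilting, and absolutely simple for $H_m$. If $T$ is tilting then so is
$\St_m\otimes T^{F^m}$, and for any module $N$ the submodule
$\St_m\otimes\Hom_{H_m}(\St_m,N)$ is a direct summand of $N$. These
facts can be found in \cite[II.3.18--19 and II.10.4--5]{jan}.

\begin{lem}\label{split}
An injective homomorphism of finite dimensional $H$-modules splits after
tensoring with $\St_m$, for all sufficiently large $m$.
\end{lem}
\begin{proof}
Let $N$ be finite dimensional. For large $m$ the weight
$(p^m-1)\rho+\nu$ is dominant for every weight $\nu$ of $N$. Then
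$\St_m\otimes N$ has a good filtration, by the tensor identity and
Kempf's vanishing theorem. The same applies to its dual, so
$\St_m\otimes N$ is tilting. The lemma follows, as short exact sequences
of tilting modules split.
\end{proof}

The homomorphism $u$ in the next result will only play a role in Section
\ref{pisec}.

\begin{prop}\label{transfer}
Suppose that there is an infinite independent family of invariants $f_i$
in tilting $H$-modules $T_i$. Let $u$ be a nonzero homomorphism of
finite dimensional $H$-modules. Then there is an infinite independent
family of invariants $x_i$ in tensor spaces, such that $x_i$ and
$u\otimes x_i$ generate the same tensor ideal for each $i$.
\end{prop}
\begin{proof}
Choose $m_0$ such that the embedding of each exterior power of $W$ or
$W^*$ in the corresponding tensor power splits after tensoring with
$\St_{m_0}$. Being indecomposable and tilting, $\St_{m_0}$ embeds in a
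tensor space. That space therefore has a nonzero summand of the form
$Q=\St_{m_0}\otimes Q'$. By the choice of $m_0$, the module $Q\otimes T$
is a summand of a tensor space for every indecomposable tilting module
$T$.

We may regard $u$ as an invariant. Choose $m$ such that both $u$ and the
coevaluation $\one\to Q\otimes Q^*$ split after tensoring with
$\St=\St_m$. Consider the tilting modules and invariants
$$T_i'=\St\otimes\St^*\otimes T_i^{F^m}\quad\text{and}\quad
f_i'=\mathrm{coev}_{\St}\otimes f_i.$$
As $\End_{H_m}(\St)$ is one-dimensional, the $H_m$-fixed points of
$T_i'$ form a copy of $T_i^{F^m}$, in which $f_i'$ corresponds to $f_i$.
So any equation $f_i'=\sum_{l\neq i}\phi_lf_l'$ would restrict to an
equation of the same kind between the $f_l$. By Lemma \ref{indep} the
$f_i'$ are independent.

By Remark \ref{easy}(ii) we can pass to an independent family of
components $f_i''$ in indecomposable summands $T_i''$ of the $T_i'$. By
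the choice of $m$, the module $T_i'$ is a summand of
$Q\otimes(Q^*\otimes T_i')$, and $Q^*\otimes T_i'$ is tilting. It
follows from the first paragraph and the Krull--Schmidt theorem that
$T_i''$ is a summand of a tensor space. Let $x_i$ be the image of
$f_i''$ in that space, which generates the same tensor ideal as $f_i''$.

Finally, $u\otimes\mathrm{id}_{T_i'}$ is split injective by the choice
of $m$, and hence so is $u\otimes\mathrm{id}_{T_i''}$. Composing
$u\otimes f_i''=(u\otimes\mathrm{id}_{T_i''})\circ f_i''$ with a
splitting gives back $f_i''$, as required.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $k$ be a field of characteristic $p>0$. For each $\delta\in\FF_p$
there are elements $x_i\in\FF_p\Sigma_{d_i}$, for $i\geq1$, which form
an independent family in $\WB(\delta)$. Hence the tensor ideals of
$\WB(\delta)$ satisfy the ascending chain condition if and only if
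$\delta\notin\FF_p$.
\end{thm}
\begin{proof}
Let $W$ have dimension $2p^2+r\in\cN$, where $0\leq r<p$ represents
$\delta$. By Theorem \ref{glinv} and Proposition \ref{transfer} there is
an infinite independent family of invariants in tensor spaces for
$\GL(W)$. The centre acts trivially on a tensor space with a nonzero
invariant, so each of these spaces has the form
$W^{\otimes d}\otimes(W^*)^{\otimes d}$. Regard the invariants as
endomorphisms of $W^{\otimes d}$ and lift them along (\ref{fft}). The
lifts are independent by Remark \ref{easy}(i) and (iii). The last
sentence now follows from Proposition \ref{generic}.
\end{proof}

Note that each $d_i$ is positive, as a nonzero scalar generates the
whole category.

\begin{cor}\label{symgroup}
Let $k$ be a field of characteristic $p>0$. Then no $x_i$ lies in the
two-sided ideal of $k\Sigma_\infty$ generated by the others. In
particular $k\Sigma_\infty$ has uncountably many two-sided ideals, and
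they do not satisfy the ascending chain condition.
\end{cor}
\begin{proof}
The inclusion $k\Sigma_d\subset k\Sigma_{d+1}$ takes $x$ to
$x\otimes\mathrm{id}_V$. If $d\geq1$ then we recover $x$ by multiplying
by the transposition $(d,d+1)$ and joining the two ends of the last
strand. So $x$ and $x\otimes\mathrm{id}_V$ generate the same tensor
ideal. A dependence in $k\Sigma_\infty$ would take place in some
$k\Sigma_d$, and so would contradict Theorem \ref{main}.
\end{proof}

\begin{cor}\label{matrices}
Let $k$ be a field of characteristic $p>0$. The ideals of
$k[z_{ab}:a,b\geq1]$ which are stable under the action of
$\GL_\infty\times\GL_\infty$ on rows and columns do not satisfy the
ascending chain condition.
\end{cor}
\begin{proof}
For $x=\sum_\sigma c_\sigma\sigma\in k\Sigma_d$ set
$x(z)=\sum_\sigma c_\sigma z_{1,\sigma(1)}\cdots z_{d,\sigma(d)}$. Fix
$i$. Take the polynomials obtained from the $x_l(z)$ with $l\neq i$ by
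substituting arbitrary (not necessarily distinct) row and column
indices, and multiply them by monomials. These products span a stable
ideal, and each is homogeneous in every row and column. If $x_i(z)$ lay
in this ideal, then it would be a combination of those products which
involve each of the first $d_i$ rows and columns exactly once, and no
others. Thus $x_i$ would lie in the two-sided ideal of $k\Sigma_{d_i}$
generated by the other $x_l$ with $d_l\leq d_i$, contrary to Corollary
\ref{symgroup}.
\end{proof}

As only multilinear polynomials were used, the corresponding twisted
commutative algebra $\bigoplus_dk\Sigma_d$ of \cite{nss} is not
noetherian either.

\section{A counterexample to the multilinear Specht problem}
\label{pisec}

A noncommutative polynomial in $a_1,\ldots,a_d$ is \emph{multilinear} if
it is a linear combination of the monomials
$a_{\sigma(1)}\cdots a_{\sigma(d)}$. A polynomial is a
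\emph{consequence} of a set of polynomials if it vanishes identically on
every associative algebra on which they do. Equivalently, it lies in the
smallest ideal of the free algebra which contains them and is closed
under substitution. What follows applies equally to algebras with and
without a unit.

Let $W$ have dimension $n$, and set $A=\End(W)=W\otimes W^*$. A
multilinear polynomial in $d$ variables defines a $\GL(W)$-homomorphism
$A^{\otimes d}\to A$. For $x\in\FF_p\Sigma_d$ we define
$\Tr_x:A^{\otimes d}\to\one$ by
$$\Tr_x(a_1,\ldots,a_d)=\tr\big(x\circ(a_1\otimes\cdots\otimes a_d)\big).$$
This corresponds by duality to the action of $x$ on $W^{\otimes d}$, and
so generates the same tensor ideal. For a permutation $\sigma$ the
function $\Tr_\sigma$ is a product of traces of monomials, one for each
cycle of $\sigma$.

We will remove traces by Razmyslov's method of absorbing them into a
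Capelli polynomial \cite{raz}. A little extra care is needed because $p$
may divide $n$.

\begin{lem}\label{absorb}
There is a nonzero homomorphism $u:A^{\otimes N}\to A$, for some $N$,
such that $u\otimes\Tr_x$ is defined by a multilinear polynomial for all
$d$ and all $x\in\FF_p\Sigma_d$.
\end{lem}
\begin{proof}
The Capelli polynomial
$$c=\sum_{\sigma\in\Sigma_{n^2}}\sgn(\sigma)\,
y_{\sigma(1)}z_1y_{\sigma(2)}z_2\cdots y_{\sigma(n^2)}z_{n^2}$$
is nonzero on $A$, as one sees by substituting matrix units. It is
alternating in $n^2=\dim A$ variables. Hence for any linear map
$\psi:A\to A$, the sum over $i$ of the results of replacing $y_i$ by
$\psi(y_i)$ equals $\tr(\psi)c$. The map $y\mapsto ayb$ has trace
$\tr(a)\tr(b)$, and so
$$\tr(a)\tr(b)\,c=\sum_ic(y_1,\ldots,ay_ib,\ldots,y_{n^2};z).$$
Applying this repeatedly, we see that $c\otimes\Tr_\sigma$ is defined by
a multilinear polynomial whenever $\sigma$ has an even number of cycles.

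Let $s_0$ and $s_1$ be the sums of those elements of $\Sigma_{n+1}$ with
an even, respectively odd, number of cycles. Up to sign $s_0-s_1$ is the
antisymmetriser, which is zero on $W^{\otimes(n+1)}$. So
$\Tr_{s_0}=\Tr_{s_1}$. This function is nonzero, since for a basis $w_a$
of $W$ the element $s_0$ takes
$w_1\otimes w_1\otimes w_2\otimes\cdots\otimes w_n$ to the sum of its
distinct rearrangements.

Set $u=c\otimes\Tr_{s_0}$. If the number of cycles of $\sigma$ has
parity $\epsilon\in\{0,1\}$, then
$u\otimes\Tr_\sigma=c\otimes\Tr_{s_\epsilon\otimes\sigma}$, and every
permutation occurring in $s_\epsilon\otimes\sigma$ has an even number of
cycles. The result follows by linearity.
\end{proof}

\begin{thm}\label{specht}
For each prime $p$ there are multilinear polynomials
$\varphi_1,\varphi_2,\ldots$ with integer coefficients such that, over
any field of characteristic $p$, no $\varphi_i$ is a consequence of the
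others. This remains true if the multilinear identities of
$2p\times2p$ matrices are added to the hypotheses.
\end{thm}
\begin{proof}
Let $n=2p$, and let $u$ be as in Lemma \ref{absorb}. By Theorem
\ref{glinv}, Proposition \ref{transfer} and (\ref{fft}), there are
elements $x_i\in\FF_p\Sigma_{d_i}$ such that the homomorphisms
$u\otimes\Tr_{x_i}$ form an infinite independent family. They remain
independent over any field of characteristic $p$. Let $\varphi_i$ be a
multilinear polynomial which defines $u\otimes\Tr_{x_i}$, with its
coefficients lifted to $\ZZ$.

The consequences of a set of multilinear polynomials $\varphi$ are
spanned by the elements $w\,\varphi(w_1,\ldots,w_d)\,w'$, where $w$,
$w'$ and the $w_a$ are monomials. These elements are homogeneous in each
variable, so a multilinear consequence is a linear combination of those
which are multilinear. The homomorphism defined by such an element is
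built from that defined by $\varphi$ using the multiplication and unit
of $A$ and permutations of tensor factors. It therefore lies in the
tensor ideal generated by the latter homomorphism. The identities of $A$
define zero. Thus if $\varphi_i$ were a consequence as in the statement,
then $u\otimes\Tr_{x_i}$ would lie in the tensor ideal generated by the
other members of the family, which is not the case.
\end{proof}

The ideals of the associative operad are the systems of multilinear
polynomials which are closed under taking multilinear consequences. As
any dependence over $\ZZ$ could be reduced modulo $p$, we obtain

\begin{cor}
Over a field of positive characteristic, and over $\ZZ$, the associative
operad has uncountably many ideals, and they do not satisfy the
ascending chain condition.
\end{cor}

\section{The ordinary Brauer algebra}\label{brauersec}

The \emph{Brauer category} is defined in the same way as $\WB(\delta)$,
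but with a single self-dual letter $V$ and with all pairings allowed.
Its endomorphism algebras are the Brauer algebras $B_r(\delta)$.
\emph{Throughout this section we assume that $p$ is odd.}

Now let $U_M$ have basis $u_1,\ldots,u_M$, and let
$G(M)=\Spin(U_M\oplus U_M^*)$ act on its spin module $\Lambda(U_M)$. If
$W$ is a quadratic space with an orthonormal basis $w_1,\ldots,w_n$,
then $G(M)$ acts diagonally on
$\Lambda(W\otimes U_M)\cong\Lambda(U_M)^{\otimes n}$, and commutes with
the natural action of $\OO(W)$. We will need two known results for the
orthogonal group. First, every $\OO(W)$-endomorphism of this module is
given by an element of $\Dist(G(M))$ \cite{ar}. Second, the
$\OO(W)$-invariants in $W^{\otimes2d}$ are spanned by the images of
Brauer diagrams \cite{dp}.

\begin{thm}\label{brauer}
Let $k$ be a field of odd characteristic $p$, and let $\delta\in\FF_p$.
Then the Brauer category with parameter $\delta$ contains an infinite
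independent family of invariants.
\end{thm}
\begin{proof}
We apply Section \ref{frob} with $R_1(M)$ dual to the even part of
$\Lambda(U_M)$, and with $v=1$. Thus $R_1(M)$ has a basis $e_A$ dual to
the $u_A$ with $|A|$ even, and $t=e_\emptyset$. A dense subset of the
orbit of $v$ consists of the nonzero multiples of $\exp(z)$ with
$z\in\Lambda^2U_M$, where the exponential is formed with divided powers.
Setting $u_{M+1}=0$ preserves vectors of this form. So the maps
$u_A\mapsto u_A$ and $e_A\mapsto e_A$ give inclusions of $D_n(M)$ and
$R_n(M)$ in the next level, which replace (\ref{levels}). As before they
preserve the pairing, and the unions have finite dimensional weight
spaces.

Let $j=4i\leq M$ and $S=\{1,\ldots,j\}$. For $A\subseteq S$ of even size
define $A'$ and $\varepsilon(A)$ as in Section \ref{glsec}, and set
$\eta(A)=(-1)^{|A|/2}\varepsilon(A)$, so that $\eta(A)=\eta(A')$. Taking
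half the coefficient of $u_S$ in $\exp(-z)\wedge\exp(z)=1$ gives a
quadratic relation with polarisation
$$q_i=\sum_{|A|\text{ even}}\eta(A)\,e_A\otimes e_{A'}.$$
To see that the $q_i$ are independent, adjoin a square root $\zeta$ of
$-1$. Regard $R_1(M)\otimes R_1(M)$ as a submodule of
$\Lambda(W_2\otimes U_M^*)$, where $W_2$ has orthonormal basis
$w_1,w_2$. Then $2q_i$ is the sum of the two vectors
$$\bigwedge_{a\in S}\big((\pm\zeta w_1+w_2)\otimes e_a\big),$$
which have weights $\pm4i$ for the torus $\SO(W_2)$. This torus commutes
with $G(M)$, so the sum of the submodules generated by the $q_i$ is
direct.

Choose an odd $n\in\cN$ representing $\delta$. This is possible with
$n=2p^3+pr'+r$, where $r'\in\{0,1\}$ and $0\leq r<p$. The proof of
Proposition \ref{dualindep} now gives an infinite independent family of
weight vectors in $D_n(\infty)$. As $\OO(W)$ fixes $v^{\otimes n}$,
these are $\OO(W)$-invariants in modules
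$\bigotimes_a\Lambda^{\gamma_a}W$ of even total degree. They are
independent as invariants by the last paragraph of the proof of Theorem
\ref{glinv}, with the first result quoted above in place of Theorem
\ref{howe}.

Since $\OO(W)=\SO(W)\times\{\pm1\}$, homomorphisms between modules of
even degree are the same for both groups. So Proposition \ref{transfer}
gives an infinite independent family of $\OO(W)$-invariants in even
tensor powers of $W$. By the second result quoted above these lift to
the Brauer category, and we conclude by Remark \ref{easy}.
\end{proof}

\begin{cor}
In odd characteristic the $\GL_\infty$-stable ideals in the coordinate
ring of infinite symmetric matrices do not satisfy the ascending chain
condition. The same holds for skew-symmetric matrices.
\end{cor}
\begin{proof}
To a pairing $\{a_1,b_1\},\ldots,\{a_d,b_d\}$ of $\{1,\ldots,2d\}$
attach the monomial $z_{a_1b_1}\cdots z_{a_db_d}$. In the skew-symmetric
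case multiply it by the sign of the permutation
$(a_1,b_1,\ldots,a_d,b_d)$. This turns the invariants in Theorem
\ref{brauer} into polynomials. Suppose that one of these lies in the
stable ideal generated by the others. Arguing as in Corollary
\ref{matrices}, the corresponding invariant is a linear combination of
invariants obtained from the others by adjoining pairs and relabelling.
These operations preserve tensor ideals, and we have a contradiction.
\end{proof}

\section{Concluding remarks}

We have seen that in characteristic $p$ the category $\WB(\delta)$ has
either two tensor ideals or uncountably many, according as $\delta$ lies
outside or inside the prime field. So there can be no countable list of
them as there is in characteristic zero. The same division of cases
occurs in \cite{cddm}, where it separates the parameters for which the
blocks come from symmetric groups from those for which the affine Weyl
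group appears.

The carries $h_i$ are given by explicit formulas, but the elements $x_i$
and $\varphi_i$ depend on choices of dual vectors and of splittings. We
have not found closed expressions for them. Nor do we claim that $2p$ is
the least value of $n$ for which Theorem \ref{glinv} holds. Some lower
bound is needed, as the nonzero tensor ideals of tilting modules for
$\mathrm{SL}_2$ form a descending chain \cite{cou18}. Theorem
\ref{specht} concerns identities imposed in addition to those of
$2p\times2p$ matrices, and does not decide whether the latter have a
finite basis.

Two natural cases are not covered here. One is the ordinary Brauer
category in characteristic two. The other is the quantised walled Brauer
category at a complex root of unity. Tensor ideals for the corresponding
quantum groups are studied in \cite{ceo}, and the failure of local
finiteness for affine $W$-graphs found by Lusztig \cite{lusztig}
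suggests that infinite independent families should exist there as well.
To apply our method one would need a quantum substitute for Theorem
\ref{carry}.

\begin{thebibliography}{CDDM08}

\bibitem[AR96]{ar}
A.~M. Adamovich and G.~L. Rybnikov, \emph{Tilting modules for classical
groups and Howe duality in positive characteristic}, Transform. Groups
\textbf{1} (1996), 1--34.

\bibitem[And04]{andersen}
H.~H. Andersen, \emph{Cells in affine Weyl groups and tilting modules},
Representation theory of algebraic groups and quantum groups, Adv. Stud.
Pure Math., vol.~40, 2004, pp.~1--16.

\bibitem[BK99]{bk}
A.~A. Baranov and A.~S. Kleshchev, \emph{Maximal ideals of modular group
algebras of the finitary symmetric and alternating groups}, Trans. AMS
\textbf{351} (1999), 595--617.

\bibitem[Bel99]{belov}
A.~Ya. Belov, \emph{On non-Spechtian varieties}, Fundam. Prikl. Mat.
\textbf{5} (1999), 47--66 (in Russian).

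\bibitem[CDDM08]{cddm}
A.~Cox, M.~De Visscher, S.~Doty, and P.~Martin, \emph{On the blocks of
the walled Brauer algebra}, J. Algebra \textbf{320} (2008), 169--212.

\bibitem[CEO25]{ceo}
K.~Coulembier, P.~Etingof, and V.~Ostrik, \emph{Tensor ideals of abelian
type and quantum groups}, arXiv:2511.08859.

\bibitem[Cou18]{cou18}
K.~Coulembier, \emph{Tensor ideals, Deligne categories and invariant
theory}, Selecta Math. \textbf{24} (2018), 4659--4710.

\bibitem[Cou24]{cou24}
K.~Coulembier, \emph{Inductive systems of the symmetric group,
polynomial functors and tensor categories}, arXiv:2406.00892.

\bibitem[Cou26]{cou26}
K.~Coulembier, \emph{Maximal ideals in the finitary symmetric group
algebra in characteristic two}, arXiv:2608.18782.

\bibitem[Don93]{donkin}
S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z.
\textbf{212} (1993), 39--60.

\bibitem[DP76]{dp}
C.~De Concini and C.~Procesi, \emph{A characteristic free approach to
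invariant theory}, Adv. in Math. \textbf{21} (1976), 330--354.

\bibitem[FL76]{fl}
E.~Formanek and J.~Lawrence, \emph{The group algebra of the infinite
symmetric group}, Israel J. Math. \textbf{23} (1976), 325--331.

\bibitem[Gan24]{gan}
K.~Ganapathy, \emph{Non-noetherian GL-algebras in characteristic two},
preprint, 2024.

\bibitem[Gri99]{grishin}
A.~V. Grishin, \emph{Examples of T-spaces and T-ideals in characteristic
2 without the finite basis property}, Fundam. Prikl. Mat. \textbf{5}
(1999), 101--118 (in Russian).

\bibitem[Jan03]{jan}
J.~C. Jantzen, \emph{Representations of algebraic groups}, second ed.,
Mathematical Surveys and Monographs, vol.~107, AMS, 2003.

\bibitem[Juc74]{jucys}
A.-A.~A. Jucys, \emph{Symmetric polynomials and the center of the
symmetric group ring}, Rep. Math. Phys. \textbf{5} (1974), 107--112.

\bibitem[Kem87]{kemer}
A.~R. Kemer, \emph{Finite basis property of identities of associative
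algebras}, Algebra and Logic \textbf{26} (1987), 362--397.

\bibitem[Koi89]{koike}
K.~Koike, \emph{On the decomposition of tensor products of the
representations of classical groups: by means of universal characters},
Adv. in Math. \textbf{74} (1989), 57--86.

\bibitem[Lus97]{lusztig}
G.~Lusztig, \emph{Nonlocal finiteness of a $W$-graph}, Represent. Theory
\textbf{1} (1997), 25--30.

\bibitem[NSS16]{nss}
R.~Nagpal, S.~V. Sam, and A.~Snowden, \emph{Noetherianity of some degree
two twisted commutative algebras}, Selecta Math. \textbf{22} (2016),
913--937.

\bibitem[Raz94]{raz}
Yu.~P. Razmyslov, \emph{Identities of algebras and their
representations}, Translations of Mathematical Monographs, vol.~138,
AMS, 1994.

\bibitem[Shc99]{shch}
V.~V. Shchigolev, \emph{Examples of infinitely based T-ideals}, Fundam.
Prikl. Mat. \textbf{5} (1999), 307--312 (in Russian).

\bibitem[Tur89]{tur}
V.~Turaev, \emph{Operator invariants of tangles and $R$-matrices}, Izv.
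Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989), 1073--1107 (in Russian).

\bibitem[VL70]{vl}
M.~R. Vaughan-Lee, \emph{Varieties of Lie algebras}, Quart. J. Math.
\textbf{21} (1970), 297--308.

\end{thebibliography}
\end{document}
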